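# Global stability of Minkowski space for the massive Einstein–Vlasov–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Minkowski space is nonlinearly stable for the Einstein equations coupled to an electromagnetic field and to finitely many species of massive charged collisionless particles. No symmetry is imposed, the total charge need not vanish, and the particle densities are only required to decay polynomially in position and in momentum. The spacetime is future causally geodesically complete, and the velocity averages and their derivatives decay at the sharp rate $t^{-3}$. High velocities are controlled by a null structure of the gravitational and electromagnetic forces, which we use in the Jacobi equation of the charged trajectories. It is combined with a vector field estimate for velocity averages which loses no derivative.

## 1. Introduction

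We consider a self-gravitating plasma made of $K$ species. It is governed by the Einstein–Vlasov–Maxwell system

$$\mathrm{Ric}(g)-\tfrac12R(g)\,g=T[F]+T[f],\qquad dF=0,\qquad \nabla^\mu F_{\mu\nu}=-J_\nu, \tag{1.1}$$

$$f_k\ \text{ is constant along the solutions of }\ \nabla_uu^\mu=\frac{e_k}{m_k}F^\mu{}_\nu u^\nu . \tag{1.2}$$

The unknowns and the source terms are the following.

- $g$ is a Lorentzian metric on a four-dimensional manifold, $F$ is a 2-form, and $T[F]_{\mu\nu}=F_{\mu\alpha}F_\nu{}^\alpha-\frac14g_{\mu\nu}F_{\alpha\beta}F^{\alpha\beta}$.
- The species $k$ has mass $m_k>0$ and charge $e_k\in\mathbb R$. Its density $f_k\ge0$ is defined on the bundle of future unit timelike vectors $u$, whose fibres carry the induced volume form $d\mu$.
- With $\mathcal N_k^\mu=\int f_ku^\mu d\mu$, we have $J=\sum_ke_k\mathcal N_k$ and $T[f]^{\mu\nu}=\sum_km_k\int f_ku^\mu u^\nu d\mu$.

### 1.1 Previous work on the stability of Minkowski space

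In vacuum, stability is due to Christodoulou–Klainerman [CK]. Lindblad–Rodnianski [LR1, LR2] gave a proof in wave coordinates. The Einstein–Maxwell equations without charged matter were treated by Zipser [Z], Loizelet [Lo] and Speck [Sp].

For uncharged massive Vlasov matter, the spherically symmetric case goes back to Rein–Rendall [RR]. The symmetry was removed by Lindblad–Taylor [LT] for compactly supported densities, and by Fajman–Joudioux–Smulevici [FJS2] for data which are Schwarzschild outside a compact set. Wang [W1] then removed all support assumptions. For uncharged massless particles, see [T, BFJST].

Much less is known for charged particles. Local existence is contained in [BC], and Noundjeu [N] proved small data global existence in spherical symmetry. To our knowledge, stability was not known without symmetry, even for compactly supported densities (see the survey in [KU, Section 3.2.2]). The results for Einstein–Vlasov do not apply, since $T[F]$ concentrates near the light cone. Those for Einstein–Maxwell do not apply either, since the particles source both fields for all time.

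### 1.2 The vector field method and the null structure of the Vlasov–Maxwell system

On flat space, small solutions were constructed by Glassey–Strauss [GS] for compactly supported data. Bigorgne [B1] removed the support assumptions in dimension $n\ge4$, building on the kinetic vector field method of [FJS1]. Dimension three was treated in [B2, W2, B3].

Our starting point is the mechanism found in [B1]. When the Lorentz force is expanded in a null frame, the slowly decaying components of the field come with small components of the velocity. The smallest one measures the speed at which the particle crosses the outgoing light cones, so it turns decay in $t-|x|$ into integrability in time. As in [B1], we also use the Lorenz gauge to gain decay, and we estimate velocity averages with commutation vector fields and weights preserved by the flow.

### 1.3 The main result

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $]-\infty,\frac12]$ and to $1$ on $[\frac34,\infty[$, and let $r=|x|$. An *initial data set* consists of the following smooth objects on $\mathbb R^3$, subject to the Einstein and Gauss constraints: a metric $\bar g$, a second fundamental form $\bar k$, an electric field $E$, a magnetic field $d\mathfrak a$, and densities $f_{0k}(x,u)$, $u\in\mathbb R^3$. We assume that

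$$\bar g_{ij}=\Big(1+\chi(r)\frac{2M}{r}\Big)\delta_{ij}+\bar g^1_{ij},\qquad E_i=\chi(r)\frac{Qx_i}{r^3}+E^1_i,$$

where $\bar g^1$ and $\mathfrak a$ tend to $0$ at infinity. Thus $M$ is the mass and $4\pi Q$ is the total charge.

**Theorem 1.1.** *Let $N\ge10$ and $0<\gamma\le\frac1{10}$. There exist $D=D(N)$ and $\epsilon_0>0$, depending also on $\gamma$ and on the masses and charges, with the following property. Suppose that $\epsilon\le\epsilon_0$ and*

$$|M|+|Q|+\sum_{|\alpha|\le N}\Big(\big\|\langle x\rangle^{\frac12+\gamma+|\alpha|}\partial_x^\alpha(\partial_x\bar g^1,\bar k,\partial_x\mathfrak a,E^1)\big\|_{L^2}+\sum_k\sup_{x,u}\,(1+|x|+|u|)^D|\partial^\alpha_{x,u}f_{0k}|\Big)\le\epsilon. \tag{1.3}$$

*Then the data, placed on $\{t=1\}$, launch a classical solution of (1.1)–(1.2) in wave coordinates on $[1,\infty[\times\mathbb R^3$. Moreover:*

- *All causal geodesics and all particle trajectories are future complete.*
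- *The metric converges uniformly to the Minkowski metric, and $|F|\lesssim\epsilon t^{-1}$.*
- *$|T[f]|+|J|\lesssim\epsilon(t+r)^{-3}$. The same holds after applying up to $N-3$ translations, rotations, boosts or scalings.*

Theorem 6.1 gives the detailed estimates, and shows that the rate $t^{-3}$ is attained.

**Remark 1.2.** No relation is assumed between $e_k$ and $m_k$, and $Q$ may be nonzero. We have not tried to optimize $N$ or $D$. The decay assumed on the metric is that of [LR2, LT]. In the uncharged case, [W1] allows slower decay.

### 1.4 The main difficulties and ingredients of the proof

**High velocities.** A fast particle stays for a long time near the light cone, where the fields decay no faster than $t^{-1}$. A direct Grönwall argument then gives exponential growth for the derivatives of the flow. In Section 4 we introduce a single rate $a$ along each trajectory, which bounds the force and whose square bounds the tidal force. Its time integral is only logarithmic. A particle whose initial position and momentum have size $\lambda$ therefore has a linearized flow bounded by $(\lambda t)^C$, and after time $\lambda^C$ it lies in a timelike cone of speed $1-\lambda^{-11}$.

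**Velocity averages.** We split the densities dyadically in $\lambda$. Up to time $\lambda^C$, polynomial losses are absorbed by the decay of the data. Afterwards we correct the weight $tv-x$ by a solution of a damped Burgers equation. This correction has one derivative too few to be used at top order, so the last commutation is made with the uncorrected vector fields. The resulting loss is exactly the one which the wave energy can tolerate.

**Other sources.** The estimates for the fields follow the scheme of [LR2], with Lie derivatives as in [LT] and the weight introduced by Alinhac [A]. Corrected vector fields and weights for Vlasov equations appear in [Sm, FJS2, LT, B4]. The alternative between a large phase space weight and a large distance to the cone is used in [W1]. A norm balancing position and momentum variations, with a rate integrated in $t-r$ along characteristics, is used in [B4] for Vlasov–wave systems without null structure, where the bounds are exponential in the momentum.

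### 1.5 Structure of the paper

Section 2 sets up the reduced equations, and Section 3 contains the energy and Sobolev inequalities. Section 4 studies the trajectories. Section 5 proves the estimate for velocity averages. The bootstrap argument is carried out in Section 6.

## 2. Notations and preliminaries

### 2.1 Basic notations

We work on $\{t\ge1\}$, with the Minkowski metric $\eta$. We set

$$\omega=\frac xr,\quad q=r-t,\quad \tau_+=t+r,\quad \tau_-=\langle q\rangle,\quad \kappa=(1+\max(-q,0))^{1/2}\lesssim\tau_-^{1/2}.$$

Let $L=\partial_t+\partial_r$, $\underline L=\partial_t-\partial_r$ and $L_\alpha=\eta_{\alpha\beta}L^\beta=\partial_\alpha q$. The good derivatives are $\bar\partial_i=\partial_i+\omega_i\partial_t$ and $\bar\partial_0=0$, so that

$$\partial_\alpha=-L_\alpha\partial_t+\bar\partial_\alpha. \tag{2.1}$$

Derivatives act on Cartesian components, and contractions are taken afterwards. For instance, $(\partial k)_{LL}=L^\alpha L^\beta\partial k_{\alpha\beta}$. We write

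$$h=g-\eta,\qquad H=g^{-1}-\eta^{-1},\qquad \Box=\eta^{\alpha\beta}\partial_\alpha\partial_\beta,\qquad \widetilde\Box=g^{\alpha\beta}\partial_\alpha\partial_\beta.$$

Implicit constants may depend on the fixed parameters. Exponents written $C$ in powers of $\lambda$ or $\lambda t$ depend only on $N$.

### 2.2 Vector fields

Let $Z$ range over the translations, the rotations $\Omega_{ij}$, the boosts $\Omega_{0i}$ and the scaling $S$. Let $\mathcal L^I$ denote a product of $|I|$ Lie derivatives along these fields. For a tensor $\zeta$, put

$$|\zeta|_l=\sum_{|I|\le l}|\mathcal L^I\zeta|,\quad |\partial\zeta|_l=\sum_{|I|\le l}|\partial\mathcal L^I\zeta|,\quad |\bar\partial\zeta|_l=\sum_{|I|\le l}|\bar\partial\mathcal L^I\zeta|,\quad |\zeta_{LL}|_l=\sum_{|I|\le l}|(\mathcal L^I\zeta)_{LL}|.$$

The first three are equivalent to the same quantities with $Z^I$ acting on components. We recall the classical inequalities

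$$\tau_-|\partial\zeta|+\tau_+|\bar\partial\zeta|\lesssim|\zeta|_1,\qquad\qquad |\bar\partial\bar\partial\zeta|\lesssim\tau_+^{-2}|\zeta|_2\quad\text{if } r\ge t/2. \tag{2.2}$$

Together with (2.1), they give

$$k^{\alpha\beta}\partial_\alpha\partial_\beta\zeta=k_{LL}\partial_t^2\zeta+O\big(\tau_+^{-1}|k||\partial\zeta|_1\big),\qquad|\partial^2\zeta|\lesssim\tau_-^{-1}|\partial\zeta|_1. \tag{2.3}$$

The $\mathcal L_Z$ commute with the flat connection, and $\mathcal L_Z\eta^{-1}=-c_Z\eta^{-1}$ with $c_Z\in\{0,2\}$. Hence

$$\widetilde\Box\mathcal L_Z\zeta=(\mathcal L_Z+c_Z)\widetilde\Box\zeta-((\mathcal L_Z+c_Z)H)^{\alpha\beta}\partial_\alpha\partial_\beta\zeta.$$

By induction, $\widetilde\Box\mathcal L^I\zeta$ is a linear combination of the $\mathcal L^{I'}\widetilde\Box\zeta$ with $|I'|\le|I|$, and of the terms

$$(\mathcal L^{I'}H)^{\alpha\beta}\partial_\alpha\partial_\beta\mathcal L^{I''}\zeta,\qquad|I'|+|I''|\le|I|,\quad|I''|<|I|. \tag{2.4}$$

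### 2.3 The gauge conditions

We write $F=dA$ and impose the wave and Lorenz gauges

$$g^{\alpha\beta}\big(\partial_\alpha g_{\beta\mu}-\tfrac12\partial_\mu g_{\alpha\beta}\big)=0,\qquad g^{\alpha\beta}\partial_\alpha A_\beta=0. \tag{2.5}$$

The unknown $\phi=(h,A)$ is split as $\phi=\phi^0+\psi$, where $\psi=(h^1,A^1)$, $\phi^0=(h^0,A^0)$ and

$$h^0_{\mu\nu}=\chi\Big(\frac rt\Big)\frac{2M}r\delta_{\mu\nu},\qquad A^0=-\chi\Big(\frac rt\Big)\frac Qr\,dt.$$

For a symmetric 2-tensor $k$, let $\mathcal G[k]_\mu=\eta^{\alpha\beta}(\partial_\alpha k_{\beta\mu}-\frac12\partial_\mu k_{\alpha\beta})$. We have $|\partial^j\phi^0|_N\lesssim\epsilon\tau_+^{-1-j}$ for $j\le2$. A direct computation shows that $\Box\phi^0$, $\mathcal G[h^0]$ and $\eta^{\alpha\beta}\partial_\alpha A^0_\beta$ vanish for $r\ge\frac34t$.

In the rest of this section we assume that $|h|_{\lfloor N/2\rfloor}$ is small. Then, for $l\le N$,

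$$|H|_l\lesssim|h|_l,\qquad |H_{LL}|_l\lesssim|h_{LL}|_l+\sum_{i+j\le l}|h|_i|h|_j. \tag{2.6}$$

**Lemma 2.1.** *Assume (2.5). For any vector $X$ with $|X|\lesssim1$,*

$$|(\partial h)(L,X)|\lesssim|\eta(L,X)||\partial h|+|\bar\partial h|+|h||\partial h|,\qquad|(\partial A)(L)|\lesssim|\bar\partial A|+|h||\partial A|. \tag{2.7}$$

*For $|I|\le l\le N$,*

$$|(\partial\mathcal L^Ih)_{LL}|\lesssim|\bar\partial h|_l+\sum_{i+j\le l}|h|_i|\partial h|_j, \tag{2.8}$$

$$|(\partial\mathcal L^Ih^1)_{LL}|\lesssim|\bar\partial h^1|_l+\sum_{i+j\le l}|h|_i|\partial h|_j+\epsilon t^{-2}\mathbb 1_{r\le3t/4}. \tag{2.9}$$

*Proof.* By (2.1), it suffices to treat $\partial=\partial_t$, and

$$(\partial_tk)(L,X)=\tfrac12\eta(L,X)\,\partial_t\mathrm{tr}_\eta k-\mathcal G[k](X)+O(|\bar\partial k|).$$

By (2.5), $\mathcal G[h]$ is a contraction of $H$ with $\partial h$. Moreover, $\mathcal G[\mathcal L^Ik]$ is a linear combination of the $\mathcal L^{I'}\mathcal G[k]$, $|I'|\le|I|$. We apply this to $h$ and to $h^1=h-h^0$. For $A$, we use $\eta^{\alpha\beta}\partial_\alpha A_\beta=-(\partial_tA)(L)+O(|\bar\partial A|)$. ∎

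### 2.4 The reduced equations

A *null form* is a constant linear combination of the expressions $\eta^{\alpha\beta}\partial_\alpha\zeta\partial_\beta\zeta'$ and $\partial_\alpha\zeta\partial_\beta\zeta'-\partial_\beta\zeta\partial_\alpha\zeta'$, where $\zeta,\zeta'$ are components of $\phi$. A *cubic term* is a quadratic form in $\partial\phi$ whose coefficients are smooth functions of $h$ vanishing at $0$.

**Lemma 2.2.** *In the gauge (2.5), the equations (1.1) take the form*

$$\widetilde\Box\phi=\mathcal P+\mathcal Q+\mathcal C+\mathcal M. \tag{2.10}$$

*Here $\mathcal Q$ is a null form, $\mathcal C$ is cubic, and $\mathcal M=(-2T[f]+g\,\mathrm{tr}_gT[f],\,-J)$. The term $\mathcal P$ appears only in the equation for $h$. With indices raised by $\eta$,*

$$\mathcal P_{\mu\nu}=P(\partial_\mu h,\partial_\nu h)-2\partial_\mu A^\alpha\partial_\nu A_\alpha,\qquad P(k,k')=c_1\,\mathrm{tr}_\eta k\;\mathrm{tr}_\eta k'+c_2\,k^{\alpha\beta}k'_{\alpha\beta},$$

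*for numerical constants $c_1,c_2$.*

*Proof.* By [LR1, LR2], in wave coordinates $\widetilde\Box h_{\mu\nu}+2\mathrm{Ric}_{\mu\nu}$ equals $P(\partial_\mu h,\partial_\nu h)$ modulo null forms and cubic terms. We write $\equiv$ for equality modulo such terms.

The Lorenz gauge gives $\partial_\mu A^\alpha\partial_\alpha\zeta\equiv\partial_\alpha A^\alpha\partial_\mu\zeta\equiv0$. Expanding $F=dA$, we find $F_{\alpha\beta}F^{\alpha\beta}\equiv0$ and $F_{\mu\alpha}F_\nu{}^\alpha\equiv\partial_\mu A^\alpha\partial_\nu A_\alpha$. Since $T[F]$ is traceless, this gives the equation for $h$.

Using (2.5), the Maxwell equation reads

$$\widetilde\Box A_\nu=-J_\nu-\partial_\nu g^{\alpha\beta}\partial_\alpha A_\beta+g^{\alpha\alpha'}g^{\beta\beta'}\partial_\alpha g_{\beta\nu}F_{\alpha'\beta'}.$$

The last term is $\equiv-\partial_\alpha h_{\beta\nu}\partial^\beta A^\alpha\equiv0$. For the other one, the wave gauge gives

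$$\partial_\nu h^{\alpha\beta}\partial_\alpha A_\beta\equiv\partial_\alpha h^{\alpha\beta}\partial_\nu A_\beta\equiv\tfrac12\partial^\beta(\mathrm{tr}_\eta h)\,\partial_\nu A_\beta\equiv0.\qquad∎$$

We remove the one bad component of $\phi$ by setting

$$(\Pi k)_{\mu\nu}=k_{\mu\nu}-\tfrac14k_{\underline L\underline L}L_\mu L_\nu,\qquad \Pi A=A.$$

The operator $\Pi$ depends only on $\omega$ and annihilates $L_\mu L_\nu$. Let $|\Pi\partial_t\phi|_l=\sum_{|I|\le l}|\Pi\partial_t\mathcal L^I\phi|$ and

$$\mathcal R_l=\sum_{i+j\le l}|\bar\partial\phi|_i|\partial\phi|_j+\sum_{i+j+j'\le l}|\phi|_i|\partial\phi|_j|\partial\phi|_{j'}.$$

**Corollary 2.3.** *For $|I|\le l\le N$,*

$$|\mathcal L^I(\mathcal Q+\mathcal C)|+|\Pi\mathcal L^I\mathcal P|\lesssim\mathcal R_l,\qquad|\mathcal L^I\mathcal P|\lesssim\mathcal R_l+\sum_{i+j\le l}|\Pi\partial_t\phi|_i|\Pi\partial_t\phi|_j.$$

*Proof.* The $Z$ preserve the class of null forms, and a null form is $O(|\bar\partial\zeta||\partial\zeta'|+|\partial\zeta||\bar\partial\zeta'|)$ by (2.1). This treats $\mathcal Q$, and $\mathcal C$ is immediate.

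Next, $\mathcal L^I\mathcal P$ is a combination of terms $P(\partial_\mu\mathcal L^{I'}h,\partial_\nu\mathcal L^{I''}h)$, with $|I'|+|I''|\le l$, and of their analogues for $A$. By (2.1), such a term equals $L_\mu L_\nu P(\partial_t\mathcal L^{I'}h,\partial_t\mathcal L^{I''}h)+O(\mathcal R_l)$. Finally,

$$|P(k,k')|\lesssim|\Pi k||\Pi k'|+|k_{LL}||k'|+|k||k'_{LL}|,$$

and the $LL$ components are estimated by (2.8). ∎

### 2.5 The Vlasov equation

We consider one species at a time, drop the index $k$ and write $c=e/m$. Let

$$p=u^0,\qquad v=\frac up=(1,v^1,v^2,v^3),\qquad\text{so that}\quad p^{-2}=-g(v,v).$$

In expressions such as $|v|$, $v-\omega$ or $\partial_v$, we mean the spatial part of $v$. Let $\Gamma$ denote the Christoffel symbols and $\mathfrak f^\mu=-\Gamma^\mu(v,v)+cp^{-1}F^\mu{}_\nu v^\nu$. The trajectories solve

$$\frac{dx}{dt}=v,\qquad\frac{dv^i}{dt}=\mathfrak F^i:=\mathfrak f^i-v^i\mathfrak f^0,\qquad\frac{d\log p}{dt}=\mathfrak f^0. \tag{2.11}$$

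The Vlasov equation is thus $\partial_tf+v\cdot\partial_xf+\mathfrak F\cdot\partial_vf=0$.

Since $d\mu=p^4\sqrt{|\det g|}\,dv$, the components of $T[f]$, $\mathcal N$ and $\mathcal M$ are sums of *moments* $\int f\,\Phi(h,v)\,dv$. Each derivative of $\Phi$ is bounded by a power of $p$. The force $\mathfrak F$ is linear in $\partial\phi$, with coefficients of the same kind.

### 2.6 Local theory

At $t=1$ we take $g_{ij}=\bar g_{ij}$, $A_i=\mathfrak a_i$, $h_{0\mu}=h^0_{0\mu}$ and $A_0=(A^0)_0$. The derivatives $\partial_tg_{ij}$ and $\partial_tA_i$ are given by $\bar k$ and $E$. The derivatives $\partial_tg_{0\mu}$ and $\partial_tA_0$ are given by (2.5). Since $\phi^0$ satisfies the linearized gauge conditions for large $r$, the tails of order $r^{-2}$ cancel in $\partial_t\psi$, as in [LR2, Section 2]. Computing higher time derivatives from the equations, we obtain from (1.3)

$$\big\|\langle x\rangle^{\frac12+\gamma}|\partial\psi|_N(1,\cdot)\big\|_{L^2}\lesssim\epsilon. \tag{2.12}$$

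We use the standard local theory for these equations ([CB, BC]; see [Ri] for a detailed treatment of the uncharged case). There is a unique maximal solution, on $[1,T^*[\times\mathbb R^3$, with $|h|<10^{-2}$ and such that the norm in (2.12) and the norms

$$\big\|\langle x\rangle^{N+2}\langle u\rangle^{10+|\beta|}\partial_x^\alpha\partial_u^\beta f_k\big\|_{L^2_{x,u}},\qquad|\alpha|+|\beta|\le N, \tag{2.13}$$

are finite and continuous in time. The gauge conditions propagate. The solution extends beyond a finite time if these norms stay bounded and $|h|$ stays below $10^{-3}$. As usual, the top order energy identities are justified by mollification.

## 3. Energy estimates for the wave equation

Fix $0<\delta\le\gamma/4$, and let

$$w(q)=1+(1+q)^{1+2\gamma}\quad(q\ge0),\qquad w(q)=1+(1+|q|)^{-2\delta}\quad(q<0).$$

Then

$$w'\lesssim\tau_-^{-1}w\lesssim t^{2\delta}w'. \tag{3.1}$$

From now on $\|\cdot\|$ is the norm of $L^2(\mathbb R^3_x)$ at time $t$. We use the weighted Klainerman–Sobolev inequality of [LR2]:

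$$\tau_+\tau_-^{1/2}w^{1/2}|\zeta|\lesssim\big\|w^{1/2}|\zeta|_3\big\|. \tag{3.2}$$

The next two statements are variants of results of [LR2].

**Lemma 3.1.** *Suppose that $\zeta(t,r\,\cdot)\to0$ in $L^2(\mathbb S^2)$ as $r\to\infty$. Then*

$$\|w^{1/2}\tau_-^{-1}\zeta\|\lesssim\|w^{1/2}\partial_r\zeta\|,\qquad\|\tau_+^{-1}\tau_-^{-3/2}\zeta\|_{L^2(r\ge t/2)}\lesssim t^{-\frac12-\gamma}\|w'^{1/2}\partial_r\zeta\|.$$

*Proof.* Let $\varpi(q)=\int_{-\infty}^q\tau_-^{-2}w$, so that $\varpi\lesssim\tau_-^{-1}w$. Integrate the inequality

$$\partial_r(\varpi r^2\zeta^2)\ge\varpi'r^2\zeta^2+2\varpi r^2\zeta\partial_r\zeta$$

and apply the Cauchy–Schwarz inequality. This gives the first estimate. The boundary term vanishes because $\zeta^2\lesssim r^{-2-2\gamma}\int_r^\infty w|\partial_r\zeta|^2s^2ds$ for large $r$.

For $r\ge t/2$, the Cauchy–Schwarz inequality along a ray gives

$$\zeta^2\lesssim\big(t^{-1-2\gamma}+t^{-2}\tau_-^{2+2\delta}\mathbb 1_{q<0}\big)\int_{t/2}^\infty w'|\partial_r\zeta|^2s^2ds.$$

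We multiply by $\tau_-^{-3}$, integrate in $dr\,d\omega$, and use $t^{-2+2\delta}\le t^{-1-2\gamma}$. ∎

**Proposition 3.2.** *Suppose that, for a small $\epsilon_1>0$,*

$$|(\partial H)_{LL}|+|\bar\partial H|+\tau_-^{-1}|H_{LL}|\lesssim\epsilon_1t^{-1},\qquad|\partial H|+\tau_-^{-1}|H|\lesssim\epsilon_1t^{-1+\delta}\tau_-^{-1/2}.$$

*Then*

$$\|w^{1/2}\partial\zeta\|^2(t)+\int_1^t\|w'^{1/2}\bar\partial\zeta\|^2ds\lesssim\|w^{1/2}\partial\zeta\|^2(1)+\int_1^t\Big(\frac{\epsilon_1}s\|w^{1/2}\partial\zeta\|+\|w^{1/2}\widetilde\Box\zeta\|\Big)\|w^{1/2}\partial\zeta\|\,ds.$$

*Proof.* Let $Y^\alpha=g^{\alpha\beta}\partial_\beta\zeta\partial_t\zeta-\frac12\delta^\alpha_0g^{\beta\beta'}\partial_\beta\zeta\partial_{\beta'}\zeta$. Then $-Y^0\sim|\partial\zeta|^2$, and

$$\partial_\alpha Y^\alpha=\partial_t\zeta\,\widetilde\Box\zeta+\partial_\alpha H^{\alpha\beta}\partial_\beta\zeta\partial_t\zeta-\tfrac12\partial_tH^{\alpha\beta}\partial_\alpha\zeta\partial_\beta\zeta,$$

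$$L_\alpha Y^\alpha=\tfrac12|\bar\partial\zeta|^2+O\big(|H_{LL}||\partial\zeta|^2+|H||\bar\partial\zeta||\partial\zeta|\big).$$

We integrate $\partial_\alpha(wY^\alpha)=w\partial_\alpha Y^\alpha+w'L_\alpha Y^\alpha$ over $[1,t]\times\mathbb R^3$. By (2.1) and (3.1), the terms containing $H$ are bounded by

$$\epsilon_1t^{-1}w|\partial\zeta|^2+\epsilon_1t^{-1+\delta}\tau_-^{-1/2}w|\bar\partial\zeta||\partial\zeta|\lesssim\epsilon_1t^{-1}w|\partial\zeta|^2+\epsilon_1w'|\bar\partial\zeta|^2.$$

The last term is absorbed by the left-hand side. ∎

## 4. The null structure along the trajectories

In this section $(g,A)$ satisfies (2.5) on $[1,T[\times\mathbb R^3$. We assume that, for a small $\epsilon_1$,

$$|\phi|_2\lesssim\epsilon_1\tau_+^{-1+\delta}\tau_-^{1/2},\qquad|h_{LL}|\lesssim\epsilon_1\theta_0^2,\qquad\text{where }\ \theta_0^2=\frac{\tau_-}{\tau_+}. \tag{4.1}$$

In particular $|\phi|_2\lesssim\epsilon_1\theta_0$. For a causal vector $v$ with $v^0=1$, define

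$$\theta^2=\theta_0^2-g(v,v)+\chi\Big(\frac rt\Big)|v-\omega|^2,\qquad a=\frac{\theta^2}{\tau_-}\ge\frac1{\tau_+}.$$

As $\theta_0\gtrsim1$ for $r\le\frac34t$, we always have $|v-L|\lesssim\theta\lesssim1$. On the mass shell, we also have $p^{-1}\le\theta$.

### 4.1 Estimates for the force and for the tidal force

**Lemma 4.1.** *We have $|\eta(L,v)|\lesssim\theta^2$ and*

$$\eta(L,v)\le-\tfrac14|v-\omega|^2+\tfrac12g(v,v)+O(\epsilon_1\theta_0^2). \tag{4.2}$$

*Proof.* We have $\eta(L,v)=-\frac12|v-\omega|^2+\frac12g(v,v)-\frac12h(v,v)$. Moreover,

$$|h(v,v)|\lesssim|h_{LL}|+|v-\omega||h|\lesssim\epsilon_1\big(\theta_0^2+|v-\omega|^2\big).\qquad∎$$

We call a vector $X$ *admissible* if $|X|\lesssim1$ and $|\eta(L,X)|\lesssim\theta$. In particular, $v$ is admissible.

**Lemma 4.2.** *For admissible $X$ and $Y$,*

$$\theta\big(|\Gamma|+|F|\big)+|\Gamma(v,X)|+|F(v,\cdot)|+\theta^{-1}|\Gamma(v,v)|\lesssim\epsilon_1a, \tag{4.3}$$

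$$|\mathrm{Riem}(v,X,v,Y)|+|(\nabla_vF)(Y,v)|+\theta|(\nabla_XF)(Y,v)|\lesssim\epsilon_1a^2. \tag{4.4}$$

*Proof.* By (4.1) and (2.2),

$$|\partial^j\phi|\lesssim\epsilon_1\theta\tau_-^{-j}\quad(j\le2),\qquad|\bar\partial\partial^j\phi|\lesssim\epsilon_1\theta^3\tau_-^{-1-j}\quad(j\le1).$$

Also $|h||\partial\phi|\lesssim\epsilon_1\tau_+^{-2+2\delta}\lesssim\epsilon_1\theta^3\tau_-^{-1}$. If $r\le t/2$, then $\theta\gtrsim1$ and the lemma follows. We thus assume $r\ge t/2$, so that $r^{-1}\lesssim a$ and $|\bar\partial\bar\partial\phi|\lesssim\epsilon_1\theta^5\tau_-^{-2}$.

*First derivatives.* By (2.1) and Lemma 4.1,

$$|\partial\phi|\lesssim\epsilon_1a/\theta,\qquad|\partial_X\phi|\lesssim\epsilon_1a,\qquad|v^\alpha\partial_\alpha\phi|\lesssim\epsilon_1\theta a.$$

Since $v=L+O(\theta)$, the gauge estimates (2.7) give $|(\partial h)(v,X)|+|(\partial A)(v)|\lesssim\epsilon_1a$. They also give

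$$|(\partial h)(v,v)|\le|(\partial h)(L,2v-L)|+|(\partial h)(v-L,v-L)|\lesssim\epsilon_1\theta a. \tag{4.5}$$

Inserting these bounds in the definitions of $\Gamma$ and $F$ proves (4.3).

*Second derivatives.* Write $\partial^2_{XY}=X^\alpha Y^\beta\partial_\alpha\partial_\beta$, and let $X^\perp$ be the angular part of $X$. We apply (2.1) twice and use $\partial_i\omega_j=r^{-1}(\delta_{ij}-\omega_i\omega_j)$. The terms containing a good derivative are $O(\theta|\bar\partial\partial\phi|+|\bar\partial\bar\partial\phi|)$, so

$$\partial^2_{XY}\phi=\eta(L,X)\eta(L,Y)\partial_t^2\phi-r^{-1}(X^\perp\cdot Y^\perp)\partial_t\phi+O(\epsilon_1a^2). \tag{4.6}$$

Hence $|\partial^2_{XY}\phi|\lesssim\epsilon_1a^2/\theta$. Since $|\eta(L,v)|\lesssim\theta^2$ and $|v^\perp|\lesssim\theta$, we also get $|\partial^2_{vY}\phi|\lesssim\epsilon_1a^2$.

The proof of (2.8), applied to $\partial_th$, gives $|(\partial_t^2h)_{LL}|\lesssim|\bar\partial\partial h|+|\partial h|^2+|h||\partial^2h|$. Therefore $|(\partial_t^2h)(v,v)|\lesssim\epsilon_1\theta^2\tau_-^{-2}$. With (4.5) and (4.6), this yields

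$$|(\partial^2_{XY}h)(v,v)|\lesssim\epsilon_1a^2.$$

*Conclusion.* The component $\mathrm{Riem}(v,X,v,Y)$ is a linear combination of

$$(\partial^2_{vv}h)(X,Y),\quad(\partial^2_{vX}h)(v,Y),\quad(\partial^2_{vY}h)(v,X),\quad(\partial^2_{XY}h)(v,v),$$

and of $g(\Gamma(v,X),\Gamma(v,Y))$ and $g(\Gamma(v,v),\Gamma(X,Y))$. Each of these is $O(\epsilon_1a^2)$. Finally,

$$(\nabla_XF)(Y,v)=(\partial^2_{XY}A)(v)-(\partial^2_{Xv}A)(Y)-F(\Gamma(X,Y),v)-F(Y,\Gamma(X,v)).$$

Each term is $O(\epsilon_1a^2/\theta)$ in general, and $O(\epsilon_1a^2)$ if $X=v$. ∎

### 4.2 Particles move away from the light cone

Let $\lambda_0$ be a large fixed constant and $\lambda\ge\lambda_0$. A trajectory has *size $\lambda$* if $|x|+|u|\le2\lambda$ at $t=1$.

**Proposition 4.3.** *A trajectory of size $\lambda$ exists on $[1,T[$ and satisfies*

$$\int_1^ta\,ds\le C\log(\lambda t),\qquad p\le\lambda^5. \tag{4.7}$$

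*For $t\ge\lambda^{251}$, it satisfies $|v|\le1-\lambda^{-11}$, $r\le(1-\lambda^{-11})t$ and $|dv/dt|\lesssim t^{-7/5}$.*

*Proof.* Along the trajectory, $q':=dq/dt=\eta(L,v)$. By (4.2), $\theta^2\le-4q'+2\theta_0^2$, so

$$a\le-\frac{4q'}{\langle q\rangle}+\frac2t.$$

Since $q(1)\le2\lambda$ and $q(t)\ge-t$, integration gives the first estimate in (4.7).

By (2.11), (4.3) and $p^{-1}\le\theta$,

$$\Big|\frac{d\log p}{dt}\Big|+\Big|\frac{dv}{dt}\Big|\lesssim\epsilon_1\theta a. \tag{4.8}$$

For $\epsilon_1$ small and $\lambda_0$ large, we deduce that $p\le\lambda^2t^{1/100}$. The trajectory therefore exists on $[1,T[$, and (4.2) gives

$$q'\le-\lambda^{-5}t^{-1/50}+\frac{\langle q\rangle}{100\,t}.$$

In particular $q\lesssim\lambda t^{1/100}$. Let $t_1=\lambda^{250}$. For $t\ge t_1$ we have $q\le t^{9/10}$ and $\lambda^{-5}\ge t^{-1/50}$. Consequently,

$$(q+t^{9/10})'\le-\tfrac12t^{-1/25}\qquad\text{whenever }t\ge t_1\text{ and }q+t^{9/10}\ge0.$$

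As $t_1^{24/25}\gg t_1^{9/10}$, it follows that $q\le-t^{9/10}$ for all $t\ge2t_1$.

For these times, the left-hand side of (4.8) is $\lesssim|\partial\phi|\lesssim\epsilon_1t^{-7/5}$. Hence $p\lesssim\lambda^2t_1^{1/100}$ at all times, which gives $p\le\lambda^5$. For $t\ge2t_1$, we then have

$$1-|v|^2=p^{-2}+h(v,v)\ge\tfrac12\lambda^{-10},$$

because $|h|\lesssim t^{-1/2+\delta}$. Since $r(2t_1)\le2t_1$, the bound on $r$ follows by integration. ∎

**Remark 4.4.** The first part of this proof also applies to null geodesics, for which $g(v,v)=0$ and $d\log u^0/dt=-\Gamma^0(v,v)$. It gives $u^0\lesssim t^{1/100}$, with a constant depending on the geodesic.

### 4.3 A polynomial bound for the linearized flow

Let $\Psi_{t',t}$ be the flow of (2.11) in the variables $(x,v)$, from time $t$ to time $t'$.

**Proposition 4.5.** *Along any trajectory of size $\lambda$, we have $|D\Psi_{t',t}|\lesssim(\lambda(t+t'))^C$ for all $t,t'\in[1,T[$.*

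*Proof.* *The Jacobi equation.* Put $(\mathbf FX)^\mu=cF^\mu{}_\nu X^\nu$. Let $\mathsf J_0$ be the variation field of a family of trajectories parametrized by proper time. Set

$$\beta=g(\mathsf J_0,u),\qquad\mathsf J=\mathsf J_0+\beta u,\qquad\mathsf V=\nabla_u\mathsf J_0+\beta\mathbf Fu.$$

Both $\mathsf J$ and $\mathsf V$ are orthogonal to $u$, and $\nabla_u\beta=g(\mathsf J,\mathbf Fu)$. Differentiating $\nabla_uu=\mathbf Fu$ along the family gives

$$\nabla_u\mathsf J=\mathsf V+g(\mathsf J,\mathbf Fu)u,\qquad\nabla_u\mathsf V=R(u,\mathsf J)u+(\nabla_{\mathsf J}\mathbf F)u+\mathbf F\mathsf V+g(\mathsf J,\mathbf Fu)\mathbf Fu. \tag{4.9}$$

*Vectors orthogonal to $u$.* For $X\perp u$, let $|X|_g=g(X,X)^{1/2}$ and $\xi_X=X-X^0v$. The vector $\xi_X$ has no time component, and

$$X=\xi_X+g(\xi_X,u)u,\qquad|X|_g^2=g(\xi_X,\xi_X)+g(\xi_X,u)^2.$$

Therefore

$$|\xi_X|\lesssim|X|_g\lesssim p|\xi_X|,\qquad|X^0|\le p|X|_g,\qquad|g(\xi_X,v)|\le p^{-1}|X|_g.$$

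The last inequality gives $|\eta(L,\xi_X)|\lesssim(p^{-1}+|v-L|+|h|)|X|_g\lesssim\theta|X|_g$. Thus $\xi_X/|X|_g$ is admissible.

By Lemma 4.2 and the antisymmetries of $\mathrm{Riem}$ and $F$,

$$|g(\mathbf Fu,X)|\lesssim p|F(\xi_X,v)|\lesssim\epsilon_1pa|X|_g,$$

$$|g(R(u,\mathsf J)u,\mathsf V)|=p^2|\mathrm{Riem}(v,\xi_{\mathsf J},v,\xi_{\mathsf V})|\lesssim\epsilon_1p^2a^2|\mathsf J|_g|\mathsf V|_g.$$

Writing $\mathsf J=\xi_{\mathsf J}+\mathsf J^0v$ and using $\theta^{-1}\le p$, we also get

$$|g((\nabla_{\mathsf J}\mathbf F)u,\mathsf V)|\lesssim\epsilon_1p(\theta^{-1}+p)a^2|\mathsf J|_g|\mathsf V|_g\lesssim\epsilon_1p^2a^2|\mathsf J|_g|\mathsf V|_g.$$

Finally, $g(\mathbf F\mathsf V,\mathsf V)=0$. Since $t$ increases at rate $p$ in proper time, (4.9) implies

$$\Big|\frac d{dt}|\mathsf J|_g\Big|\le p^{-1}|\mathsf V|_g,\qquad\Big|\frac d{dt}|\mathsf V|_g\Big|\lesssim\epsilon_1pa^2|\mathsf J|_g. \tag{4.10}$$

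*The rate $a$ varies slowly.* By Lemma 4.1, $|d\tau_-/dt|\lesssim\theta^2=a\tau_-$. Together with $\tau_+^{-1}\le a$, this gives $|d\theta_0^2/dt|\lesssim a\theta^2$.

On the support of $\chi(r/t)$, we have $|d\omega/dt|\lesssim|v^\perp|/r\lesssim\theta a$ and $|\frac d{dt}\chi(r/t)|\lesssim a$. With (4.8), we obtain $|d\theta^2/dt|\lesssim a\theta^2$. Hence

$$\Big|\frac d{dt}\log(pa)\Big|\lesssim a.$$

It follows from (4.10) that $\mathsf n=pa|\mathsf J|_g+|\mathsf V|_g$ satisfies $|d\mathsf n/dt|\le Ca\,\mathsf n$. For $\epsilon_1$ small, the constant $C$ is absolute. By (4.7), we conclude that $\mathsf n(t')\le(\lambda(t+t'))^C\mathsf n(t)$.

*Return to coordinates.* If $(\delta x,\delta v)$ is the variation at fixed $t$, and $\xi=(0,\delta x)$, then

$$\xi_{\mathsf J}=\xi,\qquad\mathsf V=\delta u+\Gamma(\xi,u)+g(\xi,u)\mathbf Fu.$$

Thus $\xi_{\mathsf V}=p\,(0,\delta v)+O(p^2|\delta x|)$. Since $p\le\lambda^5$ and $(\lambda t)^{-1}\lesssim a\lesssim1$, the quantities $\mathsf n$ and $|\delta x|+|\delta v|$ are comparable up to a factor $(\lambda t)^C$. ∎

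## 5. Decay estimate for the velocity averages

With a logarithmic time $\sigma$ and $y=x/t$, the Vlasov equation takes the form

$$\mathbf Tf:=\partial_\sigma f+(v-y)\cdot\partial_yf+\mathcal K\cdot\partial_vf=0. \tag{5.1}$$

We study it here for a given force $\mathcal K$. For functions of $(\sigma,y)$ and of $(\sigma,y,v)$ respectively, define at each fixed $\sigma$

$$\|\rho\|_l^2=\sum_{|\alpha|\le l}\|\partial^\alpha_{\sigma,y}\rho\|^2_{L^2_y},\qquad[\Phi]_l=\sum_{|\alpha|\le l}\Big\|\sup_v|\partial^\alpha_{\sigma,y,v}\Phi|\Big\|_{L^2_y}.$$

These norms include derivatives in $\sigma$.

**Theorem 5.1.** *Let $\nu=\frac12-\delta$. Suppose that $[\mathcal K]_N\lesssim\epsilon_1e^{-\nu\sigma}$ on $[0,\sigma_*[$, with $\epsilon_1$ small. Let $f$ solve (5.1) and be supported in $\{|y|\le1,|v|\le1\}$, and put*

$$\mathfrak n=\sum_{|\alpha|\le N}\|(\partial^\alpha_{\sigma,y,v}f)(0)\|_{L^2_{y,v}}.$$

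*If $[\Phi]_N\le1$, then $\rho=e^{3\sigma}\int f\Phi\,dv$ satisfies*

$$\|\rho\|_{N-1}\lesssim\mathfrak n,\qquad\|\rho\|_N\lesssim\mathfrak n\big(1+\epsilon_1e^{(1-\nu)\sigma}\big).$$

*Moreover, $|v-y|\lesssim e^{-\nu\sigma}$ on the support of $f$. If $\sigma_*=\infty$, then $e^{3\sigma}\int f\,dv$ converges uniformly.*

### 5.1 A weight adapted to the nonlinear flow

Let $W(\sigma,y)$ solve

$$\partial_\sigma W+W\cdot\partial_yW+W=\mathcal K(\sigma,y,y+W),\qquad W(0,\cdot)=0.$$

We first record a composition estimate. If $\|W\|_N\le1$ and $l\in\{N-1,N\}$, then

$$\|\Phi(\sigma,y,y+W)\|_l\lesssim[\Phi]_l. \tag{5.2}$$

Indeed, consider a term given by the chain rule. If every factor $W$ carries at most $N-2$ derivatives, these factors are bounded by the Sobolev inequality, and we put the factor $\Phi$ in $L^2$. Otherwise, exactly one factor $W$ carries more and $\Phi$ carries at most two derivatives. We then put that factor $W$ in $L^2$.

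Computing the $\sigma$-derivatives from the equation gives $\|W(0)\|_N\lesssim\epsilon_1$. As long as $\|W\|_N\le1$, the usual energy estimate gives

$$\frac d{d\sigma}\|W\|_N+\|W\|_N\lesssim\|W\|_N^2+\epsilon_1e^{-\nu\sigma}.$$

Since $\nu<1$, the solution $W$ exists on $[0,\sigma_*[$ and

$$\|W\|_N\lesssim\epsilon_1e^{-\nu\sigma}. \tag{5.3}$$

Now introduce the weight

$$z=e^\sigma\big(v-y-W(\sigma,y)\big).$$

The equation for $W$ gives $\mathbf Tz=Bz$, where

$$B=\int_0^1(\partial_v\mathcal K)(\sigma,y,y+W+se^{-\sigma}z)\,ds-\partial_yW.$$

Since $|B|\lesssim\epsilon_1e^{-\nu\sigma}$ and $|z|\le2$ initially, we have $|z|\le3$ on the support of $f$. This proves the bound on $|v-y|$. In the coordinates $(\sigma,y,z)$,

$$\mathbf T=\partial_\sigma+(W+e^{-\sigma}z)\cdot\partial_y+(Bz)\cdot\partial_z,\qquad dv=e^{-3\sigma}dz. \tag{5.4}$$

For a function $G$ of these coordinates, let $|\!|\!|G|\!|\!|$ be the $L^2$ norm on $\{|y|\le2,|z|\le4\}$ of all its $(\sigma,y,z)$-derivatives of order at most $N-1$. We have $H^4\subset L^\infty$ in dimension six, and $\lfloor N/2\rfloor+4\le N-1$. So this is an algebra norm, and the usual commutator estimate holds for it.

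The proof of (5.2) gives $|\!|\!|\Phi|\!|\!|\lesssim[\Phi]_{N-1}$. By (5.3), the coefficients of $\partial_y$ and $\partial_z$ in (5.4) therefore have norm $O(e^{-\nu\sigma})$, which is integrable. For $G$ supported in the support of $f$, we obtain

$$|\!|\!|G(\sigma)|\!|\!|\lesssim|\!|\!|G(0)|\!|\!|+\int_0^\sigma|\!|\!|\mathbf TG|\!|\!|\,d\sigma'. \tag{5.5}$$

### 5.2 Proof of Theorem 5.1

We cannot commute (5.4) once more, because $B$ contains $\partial_yW$. We use instead the following vector fields, written in the coordinates $(\sigma,y,v)$:

$$\widehat Y_0=\partial_\sigma,\qquad\widehat Y_i=\partial_{y^i}+\partial_{v^i},\qquad\mathcal D_i=e^{-\sigma}\partial_{v^i}.$$

The first two are the scaling and the lifted boosts $t\partial_{x^i}+\partial_{v^i}$. From (5.1),

$$\mathbf T(\widehat Yf)=-e^\sigma(\widehat Y\mathcal K)\cdot\mathcal Df,\qquad\mathbf T(\mathcal D_if)=-e^{-\sigma}\widehat Y_if-(\partial_{v^i}\mathcal K)\cdot\mathcal Df.$$

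At $\sigma=0$, the chain rule and (5.3) bound the norms $|\!|\!|\cdot|\!|\!|$ of $f$, $\widehat Yf$ and $\mathcal Df$ by a multiple of $\mathfrak n$. Hence (5.5) gives $|\!|\!|f|\!|\!|\lesssim\mathfrak n$ and

$$|\!|\!|\widehat Yf|\!|\!|\lesssim\mathfrak n+\epsilon_1\int_0^\sigma e^{(1-\nu)\sigma'}|\!|\!|\mathcal Df|\!|\!|\,d\sigma',$$

$$|\!|\!|\mathcal Df|\!|\!|\lesssim\mathfrak n+\int_0^\sigma\Big(e^{-\sigma'}|\!|\!|\widehat Yf|\!|\!|+\epsilon_1e^{-\nu\sigma'}|\!|\!|\mathcal Df|\!|\!|\Big)d\sigma'.$$

Inserting the first inequality in the second gives $\sup|\!|\!|\mathcal Df|\!|\!|\lesssim\mathfrak n+\epsilon_1\sup|\!|\!|\mathcal Df|\!|\!|$. Therefore

$$|\!|\!|\mathcal Df|\!|\!|\lesssim\mathfrak n,\qquad|\!|\!|\widehat Yf|\!|\!|\lesssim\mathfrak n\big(1+\epsilon_1e^{(1-\nu)\sigma}\big).$$

By (5.4), $\rho=\int f\Phi\,dz$, which gives the estimate of order $N-1$. The term $\partial_{v^i}(f\Phi)$ has zero integral, so

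$$\partial_{y^i}\rho=\int\widehat Y_i(f\Phi)\,dz,\qquad\partial_\sigma\rho=3\rho+\int\widehat Y_0(f\Phi)\,dz.$$

Applying $\|\cdot\|_{N-1}$ to these identities gives the estimate of order $N$.

Finally, (5.4) shows that $|\partial_\sigma f|\lesssim\mathfrak ne^{-\nu\sigma}$ at fixed $(y,z)$. Hence $\int f\,dz$ converges uniformly. ∎

## 6. The Einstein–Vlasov–Maxwell equations

### 6.1 Global existence for small data

For $l\le N$, define

$$\mathcal E_l(t)=\sup_{1\le s\le t}\big\|w^{1/2}|\partial\psi|_l\big\|^2(s)+\int_1^t\big\|w'^{1/2}|\bar\partial\psi|_l\big\|^2ds.$$

The following statement contains Theorem 1.1.

**Theorem 6.1.** *Let $N\ge10$, $0<\gamma\le\frac1{10}$ and $0<\delta\le\frac\gamma4$. If (1.3) holds with $D=D(N)$ large and $\epsilon$ small enough, then $T^*=\infty$ and the following properties hold.*

- *Energy bound: $\mathcal E_N(t)\lesssim\epsilon^2t^{2\delta}$.*
- *Pointwise decay of the fields:*
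$$|\phi|_{N-5}\lesssim\frac{\epsilon t^{2\delta}}{\tau_+},\qquad|\partial\phi|_{N-3}\lesssim\frac{\epsilon t^\delta}{\tau_+\tau_-^{1/2}},\qquad|F|+|\Pi\partial h|\lesssim\frac\epsilon t.$$
- *Pointwise decay of the matter: $|T[f]|_{N-3}+\sum_k|\mathcal N_k|_{N-3}\lesssim\epsilon\tau_+^{-3}$.*
- *Asymptotic profile: $t^3\mathcal N_k^0(t,ty)$ converges uniformly to a continuous function supported in $\{|y|\le1\}$. Its integral is the total number of particles of the species $k$.*
- *Completeness: causal geodesics and particle trajectories are future complete. Each particle has a limiting velocity, of norm less than one.*

### 6.2 Structure and beginning of the proof

Let $\delta_l=\frac{l+1}{N+1}\delta$ and $\epsilon_1=\Lambda\epsilon$, where $\Lambda\ge1$ is a large constant fixed in Step 4. We choose $\epsilon$ so that $\epsilon_1$ is small. The implicit constants are then independent of $\Lambda$.

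By (2.12), there is a largest $T\in\,]1,T^*]$ such that, on $[1,T[$,

$$\mathcal E_l(t)\le\epsilon_1^2t^{2\delta_l},\qquad0\le l\le N. \tag{6.1}$$

We improve (6.1) in four steps.

1. We derive pointwise estimates for the fields, which allow us to apply Section 4.
2. We bound the moments of the densities, up to order $N$.
3. We obtain the sharp decay of $\Pi\partial_t\phi$.
4. We apply the energy estimate.

### 6.3 Step 1: Decay estimates

By (3.2),

$$|\partial\psi|_{N-3}\lesssim\epsilon_1t^\delta\tau_+^{-1}\tau_-^{-1/2}w^{-1/2}. \tag{6.2}$$

The tensor $\psi$ vanishes at spatial infinity at $t=1$, hence at all times by (6.2). We also have $|\psi|_{l+1}\lesssim\tau_+|\partial\psi|_l+|\psi|_l$. By induction, $w^{1/2}\tau_-^{-1}\mathcal L^I\psi(t)\in L^2$ for $|I|\le N$, and Lemma 3.1 applies to $\mathcal L^I\psi$.

Integrating (6.2) in $r$ from infinity gives

$$|\psi|_{N-3}\lesssim\epsilon_1t^\delta\tau_+^{-1}\tau_-^{-\gamma}\quad(q\ge0),\qquad|\psi|_{N-3}\lesssim\epsilon_1t^\delta\tau_+^{-1}\tau_-^{1/2}\quad(q<0). \tag{6.3}$$

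Adding $\phi^0$ and using (2.2), we get

$$|\phi|_{N-3}+\tau_-|\partial\phi|_{N-3}+\tau_+|\bar\partial\phi|_{N-4}\lesssim\epsilon_1t^\delta\tau_+^{-1}\kappa. \tag{6.4}$$

Let $|I|\le N-4$. Since $\partial_rL=0$, the estimates (2.9), (6.3) and (6.4) give

$$\big|\partial_r\big((\mathcal L^Ih^1)_{LL}\big)\big|\lesssim\epsilon_1t^{2\delta}\tau_+^{-2}\times\begin{cases}\tau_-^{-\gamma},&q\ge0,\\ \tau_-^{1/2},&q<0.\end{cases}$$

We integrate from infinity and use $2\delta\le\gamma$. With (2.6), this yields

$$|h_{LL}|_{N-4}+|H_{LL}|_{N-4}\lesssim\epsilon_1\tau_+^{-1}\big(1+t^{-1+2\delta}\kappa^3\big)\lesssim\epsilon_1\frac{\tau_-}{\tau_+}. \tag{6.5}$$

Thus (4.1) holds. By (2.8), (6.4) and (6.5), the hypotheses of Proposition 3.2 hold as well.

For the derivatives of high order, we use

$$\Theta=|\partial\psi|_N+\tau_-^{-1}|\psi|_N+\epsilon\tau_+^{-1}\tau_-^{-1},\qquad\text{so that}\quad|\partial\phi|_N+\tau_-^{-1}|\phi|_N\lesssim\Theta.$$

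Lemma 3.1 and a direct computation for the last term give, for $s\in\{1,\frac54\}$,

$$\|\Theta\|\lesssim\epsilon_1t^\delta,\qquad\|w^{1/2}\tau_+^{-s}\Theta\|\lesssim\epsilon_1t^{-s+\gamma}. \tag{6.6}$$

### 6.4 Step 2: Estimates for the velocity averages

**Proposition 6.2.** *If $D=D(N)$ is large enough, every moment $\mathfrak m=\int f\Phi(h,v)\,dv$ of Section 2.5 satisfies, on $[1,T[$,*

$$|\mathfrak m|_{N-3}\lesssim\epsilon\tau_+^{-3},\qquad\big\|w^{1/2}|\mathfrak m|_{N-1}\big\|\lesssim\epsilon t^{-3/2},\qquad\big\|w^{1/2}|\mathfrak m|_N\big\|\lesssim\epsilon t^{-3/2}+\epsilon\epsilon_1t^{-1+\delta}. \tag{6.7}$$

*Moreover, the norms (2.13) are bounded on bounded subintervals of $[1,T[$.*

*Proof.* Use a dyadic partition of unity to write $f=\sum f_\lambda$, with $\lambda\in\lambda_02^{\mathbb N}$. Each $f_\lambda\geq0$ solves the Vlasov equation and is carried by trajectories of size $\lambda$. Its initial $C^N_{x,u}$ norm is $O(\epsilon\lambda^{-D})$.

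Let $\mathfrak m_\lambda$ be the moment of $f_\lambda$. It suffices to prove (6.7) for $\mathfrak m_\lambda$, with $\epsilon$ replaced by $\epsilon\lambda^{C-D}$.

*A polynomial bound.* We claim that

$$\sum_{|\alpha|\le N}\|\partial^\alpha_{t,x,v}f_\lambda(t)\|_{L^2_{x,v}}\lesssim\epsilon\lambda^{-D}(\lambda t)^C. \tag{6.8}$$

On the support of $f_\lambda$, we have $p\le\lambda^5$ and $\tau_+\lesssim\lambda t$. By (6.4) and (6.6), the derivatives of $\mathcal X=(v,\mathfrak F)$ on this set are $O((\lambda t)^C)$ in $L^\infty$ up to order $N-3$, and in $L^2_xL^\infty_v$ up to order $N$.

Let $\mathbf d^l$ denote the tensor of all $(x,v)$-derivatives of order $l$. At $t=1$, the change of variables $u\mapsto v$ costs a power of $\lambda$, so the bound (6.8) holds for $\mathbf d^lf_\lambda(1)$. Differentiating the Vlasov equation gives

$$(\partial_t+\mathcal L_{\mathcal X})\mathbf d^lf_\lambda=\mathcal S_l,\qquad|\mathcal S_l|\lesssim\sum_{2\le j\le l}|\mathbf d^j\mathcal X||\mathbf d^{l-j+1}f_\lambda|,$$

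where $\mathcal L_{\mathcal X}$ is the Lie derivative on $\mathbb R^6$. Hence

$$\mathbf d^lf_\lambda(t)=\Psi_{1,t}^*\mathbf d^lf_\lambda(1)+\int_1^t\Psi_{s,t}^*\mathcal S_l(s)\,ds.$$

By Proposition 4.5, these pull-backs cost a factor $(\lambda t)^C$ in $L^2$.

Next, $\|\mathcal S_l\|_{L^2}\lesssim(\lambda t)^C\|f_\lambda\|_{H^{l-1}}$. This is clear for the terms with $j\le N-3$. If $j\ge N-2$, then $l-j+1\le3$ and $l\ge8$, and we estimate the factor $f_\lambda$ in $L^\infty_xL^2_v$ by $\|f_\lambda\|_{H^5}$.

Induction on $l$ proves (6.8) for the $(x,v)$-derivatives. The time derivatives are recovered one at a time from $\partial_tf_\lambda=-\mathcal X\cdot\mathbf df_\lambda$, with the same product estimates. Summing (6.8) over $\lambda$ bounds the norms (2.13).

*Early times.* Let $t_\lambda=\lambda^{C_1}$, where $C_1=C_1(N)\ge251$ is chosen below. If $t\le t_\lambda$, then $\tau_+$, $w$ and the coefficients of the $Z$ are $O(\lambda^C)$ on the support of $f_\lambda$. So (6.8), (6.6) and the Sobolev inequality give the required bounds on $\mathfrak m_\lambda$.

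*Late times.* For $t\ge t_\lambda$, put $\sigma=\log(t/t_\lambda)$ and $y=x/t$. By Proposition 4.3, $|y|$ and $|v|$ are at most $1-\lambda^{-11}$ on the support of $f_\lambda$.

Choose a cutoff $\chi_\lambda(y,v)$ equal to one on this set and supported in $\{|y|,|v|\le1-\frac12\lambda^{-11}\}$, whose derivatives of order $j$ are $O(\lambda^{11j})$. As $|h|\lesssim t^{-1/2+\delta}$, we have $-g(v,v)\gtrsim\lambda^{-11}$ on its support. The function $f_\lambda$ solves (5.1) with $\mathcal K=\chi_\lambda\,t\,\mathfrak F$.

We have the identities

$$\partial_\sigma=S,\qquad\partial_{y^i}=\Omega_{0i}-y^i\,\frac{S-y^j\Omega_{0j}}{1-|y|^2}.$$

Conversely, each $Z$ is a combination of $\partial_\sigma$ and $\partial_y$ whose coefficients are bounded, with all their derivatives, for $|y|\le1$. On the support of $\chi_\lambda$, this gives

$$|\zeta|_l\lesssim\sum_{|\alpha|\le l}|\partial^\alpha_{\sigma,y}\zeta|\lesssim\lambda^C|\zeta|_l,\qquad l\le N.$$

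Since $dx=t^3dy$, (6.4) and (6.6) imply that, for some $C_0=C_0(N)$,

$$[\mathcal K]_N\lesssim\lambda^{C_0}\,t\cdot t^{-3/2}\|\Theta\|\lesssim\epsilon_1\lambda^{C_0}t^{-\nu},$$

$$[\chi_\lambda\Phi]_N\lesssim\lambda^{C_0}\big(1+t^{-1/2}\|\Theta\|\big)\lesssim\lambda^{C_0}.$$

Take $C_1=\max(251,4C_0)$. Then $[\mathcal K]_N\lesssim\epsilon_1e^{-\nu\sigma}$, uniformly in $\lambda$. Theorem 5.1 applies, with $\mathfrak n\lesssim\epsilon\lambda^{C-D}$ by (6.8).

We return to the variables $(t,x)$. On the support of $\mathfrak m_\lambda$, we have $w\lesssim1$ and $\tau_+\sim t$. Moreover $e^{-3\sigma}=t_\lambda^3t^{-3}$. We obtain

$$\big\|w^{1/2}|\mathfrak m_\lambda|_l\big\|\lesssim\epsilon\lambda^{C-D}t^{-3/2}\big(1+\epsilon_1t^{\frac12+\delta}\mathbb 1_{l=N}\big),\qquad l\le N.$$

The Sobolev inequality in $y$ gives $|\mathfrak m_\lambda|_{N-3}\lesssim\epsilon\lambda^{C-D}\tau_+^{-3}$.

All the exponents $C$ are independent of $D$. We can therefore fix $D$ larger than all of them, and sum over $\lambda$. ∎

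### 6.5 Step 3: Sharp decay of the good components

**Proposition 6.3.** *With $n=\lfloor N/2\rfloor$, we have*

$$|\Pi\partial_t\phi|\lesssim\epsilon_1t^{-1},\qquad|\Pi\partial_t\phi|_n\lesssim\epsilon_1t^{-1+\delta_0}.$$

*Proof.* Let $\mathcal Z=\{t\ge16,\ |q|\le t^{1/4}\}$. Outside $\mathcal Z$ and on its boundary, (6.4) gives $|\partial\phi|_n\lesssim\epsilon_1t^{-1}$. In $\mathcal Z$, we have $r\sim t$ and $\kappa\lesssim t^{1/8}$, so (6.5) gives $|H_{LL}|_n\lesssim\epsilon_1t^{-1}$.

For a function $\zeta$,

$$r\Box\zeta=-2L(r\partial_t\zeta)+L^2(r\zeta)+r^{-1}\Delta_{\mathbb S^2}\zeta.$$

In $\mathcal Z$, the last two terms are $O(t^{-1}|\zeta|_2)$. Let $U_I=r\partial_t\mathcal L^I\phi$ with $|I|\le n$, and note that $n+2\le N-3$. By (2.3) and (6.4),

$$(2L-H_{LL}\partial_t)U_I=-r\widetilde\Box\mathcal L^I\phi+O(\epsilon_1t^{-3/2}).$$

The vector field on the left preserves $\omega$, so it commutes with $\Pi$. By Corollary 2.3, (6.4) and (6.7),

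$$r|\Pi\mathcal L^{I'}\widetilde\Box\phi|\lesssim r\big(\mathcal R_n+|\mathcal M|_n\big)\lesssim\epsilon_1t^{-2+3\delta},\qquad|I'|\le n.$$

The commutator terms (2.4) are absent when $|I|=0$. Otherwise, by (2.3), their product with $r$ equals

$$(\mathcal L^{I'}H)_{LL}\;r\partial_t\big(\mathcal L_{\partial_t}\mathcal L^{I''}\phi\big)+O(\epsilon_1t^{-3/2}),\qquad|I''|+1\le|I|.$$

Altogether,

$$\big|(2L-H_{LL}\partial_t)\Pi U_I\big|\lesssim\epsilon_1t^{-3/2}+\mathbb 1_{|I|\ge1}\,\frac{\epsilon_1}t\sum_{|I'|\le n}|\Pi U_{I'}|.$$

We integrate backwards along this vector field until we reach the boundary of $\mathcal Z$, where $|U_I|\lesssim\epsilon_1$. For $|I|=0$, this gives $|\Pi U_I|\lesssim\epsilon_1$. For the higher orders, we apply Grönwall's lemma to the supremum of $\sum_{|I|\le n}|\Pi U_I|$ over the time slices of $\mathcal Z$. It gives $|\Pi U_I|\lesssim\epsilon_1t^{O(\epsilon_1)}\lesssim\epsilon_1t^{\delta_0}$. ∎

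### 6.6 Step 4: Improvement of the energy estimates

Fix $|I|\le l\le N$. We prove that

$$\int_1^t\|w^{1/2}\widetilde\Box\mathcal L^I\psi\|\,ds\lesssim\epsilon+\epsilon_1^2t^{\delta_l}. \tag{6.9}$$

Let $b(t)=\|w'^{1/2}|\bar\partial\psi|_N\|$. We call a term $\mathcal R$ *negligible* if

$$\|w^{1/2}\mathcal R\|\lesssim\epsilon_1^2t^{-9/8}+\epsilon_1t^{-\frac{1+\gamma}2}b(t).$$

Such a term contributes $O(\epsilon_1^2)$ to (6.9). Indeed, the Cauchy–Schwarz inequality on dyadic intervals and (6.1) give

$$\int_1^Tt^{-\frac{1+\gamma}2}b\,dt\lesssim\epsilon_1\sum_{j\ge0}2^{j(\delta-\gamma/2)}\lesssim\epsilon_1.$$

By (6.6), $\epsilon_1\tau_+^{-5/4}\Theta$ is negligible.

We have to estimate the commutator terms (2.4), with $\zeta=\psi$, and the derivatives of order at most $l$ of

$$\widetilde\Box\psi=\mathcal P+\mathcal Q+\mathcal C+\mathcal M-\Box\phi^0-H^{\alpha\beta}\partial_\alpha\partial_\beta\phi^0.$$

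**The matter and the tails.** By (6.7), $\mathcal M$ contributes $O(\epsilon)$ if $l<N$, and $O(\epsilon+\epsilon\epsilon_1t^{\delta_N})$ if $l=N$. Since $|\Box\phi^0|_N\lesssim\epsilon t^{-3}\mathbb 1_{r\le3t/4}$, this term contributes $O(\epsilon)$. The derivatives of $H\partial^2\phi^0$ are $O(\epsilon\tau_+^{-2}\Theta)$, hence negligible.

**Null forms and cubic terms.** We show that $\mathcal R_N$ is negligible. In a cubic term, two factors have order at most $n$. By (6.4), the term is then $O(\epsilon_1^2t^{2\delta}\tau_+^{-2}\Theta)$.

Consider $|\bar\partial\phi|_i|\partial\phi|_j$. If $i\le N-4$, it is $O(\epsilon_1\tau_+^{-3/2+\delta}\Theta)$. Otherwise $j\le3$, and it is bounded by

$$\epsilon\tau_+^{-2}\Theta+\epsilon_1t^{-1+\delta}\tau_-^{-1/2}|\bar\partial\psi|_N.$$

By (3.1), the weighted norm of the last term is $O(\epsilon_1t^{-1+2\delta}b)$.

**The term $\mathcal P$.** By Corollary 2.3, it remains to consider $|\Pi\partial_t\phi|_i|\Pi\partial_t\phi|_j$ with $i\le j$ and $i+j\le l$. Modulo a negligible term, the second factor is bounded by $|\partial\psi|_j$. We use Proposition 6.3 for the first one.

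- If $i=0$, the weighted norm is $O(\epsilon_1^2t^{-1+\delta_l})$.
- If $i\ge1$, then $j\le l-1$, and the norm is $O(\epsilon_1^2t^{-1+\delta_0+\delta_{l-1}})$.

Since $\delta_0+\delta_{l-1}=\delta_l$, both cases contribute $O(\epsilon_1^2t^{\delta_l})$.

**The commutator terms.** By (2.3), they are bounded by

$$\big(\tau_-^{-1}|H_{LL}|_i+\tau_+^{-1}|H|_i\big)|\partial\psi|_j,\qquad i+j\le l+1,\quad i,j\le l.$$

If $i\le N-4$, the first factor is $O(\epsilon_1t^{-1})$ by (6.4) and (6.5). The contribution is then $O(\epsilon_1^2t^{\delta_l})$.

If $i>N-4$, then $j\le4$ and (6.2) applies to the second factor. The term containing $\tau_+^{-1}|H|_i$ is $O(\epsilon_1\tau_+^{-3/2+\delta}\Theta)$. For the other one, (2.6) gives

$$|H_{LL}|_N\lesssim|h^1_{LL}|_N+\epsilon\tau_+^{-1}+|\phi|_n|\phi|_N.$$

The second term on the right contributes $O(\epsilon\epsilon_1t^{\delta_l})$, because $j\le l$. The third gives a negligible term. So does the first in the region $r\le t/2$, where $\tau_-\sim\tau_+$.

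It remains to treat $\zeta=(\mathcal L^{I'}h^1)_{LL}$, with $|I'|\le N$, in the region $r\ge t/2$. By (6.2) and Lemma 3.1,

$$\big\|w^{1/2}\tau_-^{-1}\zeta\,|\partial\psi|_4\big\|_{L^2(r\ge t/2)}\lesssim\epsilon_1t^\delta\|\tau_+^{-1}\tau_-^{-3/2}\zeta\|_{L^2(r\ge t/2)}\lesssim\epsilon_1t^{\delta-\frac12-\gamma}\|w'^{1/2}\partial_r\zeta\|.$$

By (2.9) and (6.4),

$$|\partial_r\zeta|\lesssim|\bar\partial\psi|_N+\epsilon_1t^\delta\tau_+^{-1}\kappa\,\Theta+\epsilon t^{-2}\mathbb 1_{r\le3t/4}.$$

Since $w'\kappa^2\lesssim w$, (6.6) gives $\|w'^{1/2}\partial_r\zeta\|\lesssim b+\epsilon_1t^{-1+\gamma+\delta}$. This last term is therefore negligible, and (6.9) is proved.

Proposition 3.2, (2.12), (6.1) and (6.9) now give

$$\mathcal E_l(t)\lesssim\big(\epsilon^2+\epsilon\epsilon_1+\epsilon_1^3\big)t^{2\delta_l}\lesssim\big(\Lambda^{-1}+\epsilon_1\big)\epsilon_1^2t^{2\delta_l}.$$

Choosing $\Lambda$ large, and then $\epsilon$ small, improves (6.1) by a factor $\frac14$. Hence $T=T^*$. The continuation criterion of Section 2.6, together with (6.4) and Proposition 6.2, gives $T^*=\infty$.

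### 6.7 End of the proof of Theorem 6.1

The energy bound is (6.1). The estimates on $\partial\phi$, $F$, $\Pi\partial h$ and the matter follow from (6.4), (2.1) and Propositions 6.2 and 6.3.

**Decay of $\phi$.** We use Hörmander's inequality [H]. If $\zeta$ has zero Cauchy data at $t=1$, then

$$\tau_+|\zeta|(t,x)\lesssim\int_1^t\int_{\mathbb R^3}\tau_+^{-1}|\Box\zeta|_2\,dx\,ds.$$

By (2.10), (2.3) and (6.7), we have $|\Box\psi|_{N-3}\lesssim\Theta^2+\epsilon\tau_+^{-3}$. By (6.6), the integral of $\tau_+^{-1}|\Box\psi|_{N-3}$ over $[1,t]\times\mathbb R^3$ is $O(\epsilon t^{2\delta})$.

For $|I|\le N-5$, the Cauchy data of $\mathcal L^I\psi$ satisfy

$$|\mathcal L^I\psi|+\langle x\rangle|\partial\mathcal L^I\psi|\lesssim\epsilon\langle x\rangle^{-1-\gamma}.$$

By Kirchhoff's formula, the free wave with these data is $O(\epsilon\tau_+^{-1})$. Hence $|\phi|_{N-5}\lesssim\epsilon t^{2\delta}\tau_+^{-1}$.

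**The profile.** Fix $\lambda$. By Theorem 5.1, $t^3\int f_\lambda(t,ty,v)\,dv$ converges uniformly. On the support of $f_\lambda$, both $v-y$ and $h$ tend to zero uniformly. So $t^3\mathcal N^0[f_\lambda](t,ty)$ converges uniformly to a nonnegative continuous function supported in the unit ball.

The particle number $\int\sqrt{|\det g|}\,\mathcal N^0[f_\lambda]\,dx$ is conserved, and therefore equals the integral of this limit. The bounds $O(\epsilon\lambda^{C-D})$ of Step 2 allow us to sum over $\lambda$.

**Completeness.** Since $|h|$ is uniformly small, every inextendible causal curve meets every slice $\{t=\mathrm{const}\}$. Every particle trajectory, and every timelike geodesic (the case $c=0$), has some finite size $\lambda$. By Proposition 4.3, $p\le\lambda^5$, so its proper time $\int dt/p$ is infinite. The same proposition shows that $v$ converges to a limit of norm at most $1-\lambda^{-11}$. For null geodesics, the affine length $\int dt/u^0$ is infinite by Remark 4.4. ∎
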